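\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[top=25mm, bottom=25mm, left=28mm, right=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\surp}{sp}

\title{A tight structure theorem for the least eigenvalue of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
If the edges of a graph can be partitioned into cliques so that each vertex is in at most $\lambda$ of them, then its least eigenvalue is at least $-\lambda$. We prove an approximate converse: every $n$-vertex graph with least eigenvalue at least $-\lambda$ is within $O(\lambda^4n)$ edits of a union of cliques that covers each vertex $O(\lambda)$ times. The error term is optimal up to an absolute constant, and the graph may have any density. Descriptions of this kind were previously available for dense graphs, or with a Ramsey-type dependence on $\lambda$. We deduce that every $K_t$-free graph with $m$ edges has a cut of size $m/2+\Omega_t(m^{5/8+\eps_t})$ with $\eps_t>0$, improving results of Janzer, Tomon and Yip, and of Yip. We also show that a primitive strongly regular graph with least eigenvalue $-\lambda$ is a Latin square graph or a Steiner graph, or has degree $O(\lambda^4)$. This gives the correct order of magnitude in the classical theorem of Sims and Neumaier.
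\end{abstract}

\section{Introduction}

The least eigenvalue of a graph controls many of its parameters, including the size of its largest cut. One of the oldest problems of spectral graph theory is to describe the graphs for which this eigenvalue is small in absolute value.

There is an obvious source of examples. For a set $Q$ of vertices, write $J_Q=\one_Q\one_Q^T$. If the cliques $Q_1,\dots,Q_N$ partition the edges of $G$, then the adjacency matrix $A$ of $G$ agrees off the diagonal with the positive semidefinite matrix $\sum_\alpha J_{Q_\alpha}$. So if each vertex lies in at most $\lambda$ of the cliques, then the least eigenvalue $\lambda_n$ is at least $-\lambda$. For $\lambda=1$ we get the disjoint unions of cliques, and for $\lambda=2$ the line graphs. In this paper we determine how far a graph with $\lambda_n\geq-\lambda$ can be from a structure of this type.

\subsection{Graphs with small least eigenvalue}

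Cameron, Goethals, Seidel and Shult \cite{CGSS} showed that all but finitely many connected graphs with $\lambda_n\geq -2$ are generalised line graphs. For general $\lambda$, Hoffman \cite{Hoffman} proved in 1973 that one can change boundedly many pairs at each vertex to reach a union of cliques covering each vertex boundedly often. This was refined by Kim, Koolen and Yang \cite{KKY}. These two proofs rest on Ramsey's theorem, and they give no information when $\lambda$ is a small power of the degree.

It is this polynomial range that matters for MaxCut and discrepancy. For dense graphs, it is now well understood. Following conjectures of R\"aty, Sudakov and Tomon \cite{RST}, the next theorem was proved by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} with $n^{1/4-o(1)}$ in place of $n^{1/4}$. The sharp form is due to Yip \cite{Yip} and, independently, Xu and Zhou \cite{XZ}.

\begin{theorem}[\cite{JMTZ,XZ,Yip}]\label{thm:dense}
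If an $n$-vertex graph has edit distance at least $\eps n^2$ from every disjoint union of cliques, then $|\lambda_n|=\Omega_\eps(n^{1/4})$.
\end{theorem}

A construction of de Caen \cite{deCaen} shows that this bound is tight. As pointed out in \cite{JMTZ}, line graphs rule out the same conclusion for sparse graphs. In that setting, Jin, Milojevi\'c, Tomon and Zhang found a single large clique instead: if $\gamma<1/10$, the average degree $d$ is large and $|\lambda_n|\leq d^\gamma$, then there is a clique of size $d^{1-4\gamma}$. This was the key to their polynomial bound for Chowla's cosine problem.

Our main result describes the whole graph, at every density, with the optimal error term. We write $\|\cdot\|$ for the Frobenius norm.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\lambda\geq 1$, and let $G$ be an $n$-vertex graph with adjacency matrix $A$ and least eigenvalue at least $-\lambda$. Then there are sets $Q_1,\dots,Q_N\subseteq V(G)$, where $N\geq 0$, such that
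\begin{itemize}
\item[(i)] every vertex lies in at most $C\lambda$ of the sets, and any two of the sets share at most $C\lambda$ vertices;
\item[(ii)] for every $\alpha$, we have $|Q_\alpha|\geq\lambda^3$, and $G[Q_\alpha]$ has minimum degree at least $0.9|Q_\alpha|$;
\item[(iii)] $\big\|A-\sum_{\alpha}J_{Q_\alpha}\big\|^2\leq C\lambda^4n$.
\end{itemize}
\end{theorem}

In particular, $O(\lambda^4n)$ edits turn $G$ into the union of the cliques on $Q_1,\dots,Q_N$. This accounts for almost all edges as soon as $|\lambda_n|=o(d^{1/4})$. In Section \ref{sec:rounding} we show that Theorem \ref{thm:main} contains Theorem \ref{thm:dense}, and that the bound in (iii) is tight up to the value of $C$. It also extends the clique theorem of \cite{JMTZ}, up to a constant factor, from $\gamma<1/10$ to all $\gamma<1/4$.

\begin{corollary}\label{cor:clique}
Every graph with average degree $d>0$ and clique number $\omega$ satisfies $d=O(\omega|\lambda_n|^4)$.
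\end{corollary}

\subsection{Maximum cut}

The \emph{surplus} $\surp(G)$ is the amount by which the largest cut of $G$ exceeds $e(G)/2$. Edwards \cite{Edwards} proved that graphs with $m$ edges have surplus $\Omega(m^{1/2})$, and Alon \cite{Alon} showed that the correct bound for triangle-free graphs is $\Omega(m^{4/5})$. For $K_t$-free graphs, Alon, Bollob\'as, Krivelevich and Sudakov \cite{ABKS} conjectured an exponent larger than $3/4$, and Glock, Janzer and Sudakov \cite{GJS} obtained the exponent $\frac12+\frac{3}{4t-2}$.

The first exponent above $1/2$ that does not depend on $t$ was found in \cite{JMTZ}. Janzer, Tomon and Yip \cite{JTY} then gave a general method for converting eigenvalue bounds into surplus bounds, which raised it to $0.55-o(1)$. Yip \cite{Yip} reached $0.614-o(1)$, and noted that his approach has a barrier at $5/8$. Combining Corollary \ref{cor:clique} with the method of \cite{JTY}, we pass $5/8$ for every $t$.

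\begin{theorem}\label{thm:Kt}
For every $t\geq 3$, every $K_t$-free graph $G$ with $m$ edges satisfies
$$\surp(G)=\Omega_t\big(m^{\frac{5t-7}{8t-13}}\big)=\Omega_t\big(m^{\frac58+\frac{9}{64t-104}}\big).$$
\end{theorem}

This improves on the bounds above for all $t\geq 6$. We also get an estimate which is stronger for sparse graphs and allows large cliques.

\begin{theorem}\label{thm:degenerate}
Every $d$-degenerate graph $G$ with $m\geq1$ edges and clique number $\omega$ satisfies
$$\surp(G)=\Omega\Big(\frac{m}{\omega^{1/4}d^{3/4}}\Big).$$
\end{theorem}

\subsection{Strongly regular graphs}

A strongly regular graph is \emph{primitive} if both it and its complement are connected. There are two standard infinite families with least eigenvalue $-\lambda$. These are the \emph{Latin square graphs}, which come from nets with $\lambda$ parallel classes, and the \emph{Steiner graphs}, which are the block graphs of Steiner systems with blocks of size $\lambda$. The theorem of Sims and Neumaier \cite{Neumaier} (see also \cite[Section 8.6]{BVM}) says that for each $\lambda$ there are only finitely many other primitive examples.

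Neumaier's estimates bound the degree of these exceptional graphs by $O(\lambda^7)$. The work of Koolen, Lv, Markowsky and Park \cite{KLMP}, which builds on a method of Metsch, gives $O(\lambda^6)$. We find the true order of magnitude.

\begin{theorem}\label{thm:srg}
A primitive strongly regular graph with least eigenvalue $-\lambda$ which is neither a Latin square graph nor a Steiner graph has degree $O(\lambda^4)$ and has $O(\lambda^6)$ vertices.
\end{theorem}

The bound on the degree is tight. For a prime power $q$, the complement of the collinearity graph of a generalised quadrangle of order $(q,q^2)$ has degree $q^4$ and least eigenvalue $-q$, and it belongs to neither family.

\subsection{Multiplying vertices}

Write $A+\lambda I$ as the Gram matrix of vectors $x_v$. In the model example, $x_v$ is the incidence vector of the cliques through $v$. The coordinatewise product of $x_u$ and $x_v$ then identifies the clique containing the edge $uv$. Our plan is to build such a product in an arbitrary graph, using the tensor $\sum_v x_v^{\otimes 3}$. Since $A$ is a $0/1$ matrix, the product turns out to be associative up to a squared error of $O(\lambda^4n)$. As a consequence, most edges give approximate idempotents, and these yield the sets $Q_\alpha$.

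The main difficulty is that the positive eigenvalues may be spread over many scales, and errors get amplified when different scales interact. Proposition \ref{prop:scales} shows that this interaction is negligible, with no logarithmic loss.

Several ingredients have precedents. The identity $A\circ A=A$ for the entrywise product is central in \cite{JMTZ}, and higher entrywise powers are used in \cite{XZ,Yip}. Our product is a relative of the Norton algebras of association schemes \cite{CGS}. The fact that exact associativity characterises orthogonally decomposable tensors appears in \cite{BDHR}. Finally, the argument closest in spirit to ours is Shankar's recent proof \cite{Shankar} of the bound $\Omega((n/\log n)^{1/4})$ for Chowla's cosine problem, which analyses an almost idempotent Markov kernel on the circle.

\medskip

\noindent\textbf{Organisation.} Section \ref{sec:prelim} fixes the notation. We separate the eigenvalue scales in Section \ref{sec:scales}, and study the product in Section \ref{sec:product}. Theorem \ref{thm:main} and Corollary \ref{cor:clique} are proved in Section \ref{sec:rounding}. Section \ref{sec:maxcut} contains the proofs of Theorems \ref{thm:Kt} and \ref{thm:degenerate}, and Section \ref{sec:srg} that of Theorem \ref{thm:srg}.

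\section{Preliminaries}\label{sec:prelim}

For vectors, matrices and tensors, $\langle\cdot,\cdot\rangle$ is the entrywise inner product and $\|\cdot\|$ is the associated norm. The operator norm is $\|\cdot\|_{\op}$. Implied constants are absolute unless a subscript indicates otherwise.

\begin{lemma}\label{lem:few}
Let $(y_v)$ be vectors of squared norm $L$ whose pairwise inner products are at most $1$. For every vector $z$, at most $5L$ of them satisfy $\langle y_v,z\rangle>1.1\|z\|$.
\end{lemma}

\begin{proof}
If there are $k$ such vectors, then their sum has norm at least $1.1k$ and at most $(k^2+Lk)^{1/2}$. Hence $0.21k\leq L$.
\end{proof}

The following notation is in force until the end of the proof of Theorem \ref{thm:main}. We may multiply $\lambda$ by a large absolute constant, since this only changes $C$. So we assume that $\lambda$ is large and that $B=A+\lambda I$ is positive definite. Put
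$$\delta=\lambda^4n.$$
Let $\phi_1,\dots,\phi_n$ be an orthonormal eigenbasis of $B$, with eigenvalues $s_1,\dots,s_n>0$, and let $S=\operatorname{diag}(s_1,\dots,s_n)$. Note that $\sum_i s_i=\lambda n$. For each vertex $v$, define $x_v\in\R^n$ by $x_v(i)=\sqrt{s_i}\,\phi_i(v)$. These vectors form a basis of $\R^n$, and
\begin{equation}\label{eq:gram}
\langle x_u,x_v\rangle=B_{uv},\qquad \langle x_u,S^{-1}x_v\rangle=I_{uv},\qquad \sum_v x_vx_v^T=S.
\end{equation}
As the off-diagonal entries of $B$ are $0$ or $1$, for every positive integer $r$ we have
\begin{equation}\label{eq:boolean}
(B_{uv})^r=B_{uv}+(\lambda^r-\lambda)I_{uv}.
\end{equation}

Consider the symmetric tensors $\tau=\sum_v x_v^{\otimes3}$ and $T=\sum_v x_v^{\otimes4}$. They satisfy
\begin{equation}\label{eq:norms}
\|T\|^2=\sum_{u,v}(B_{uv})^4\leq\sum_{u,v}(B_{uv})^3+\delta=\|\tau\|^2+\delta .
\end{equation}
We view tensors of order four also as $n^2\times n^2$ matrices. Let $D:\R^n\to\R^n\otimes\R^n$ be the linear map with $Dx_v=x_v\otimes x_v$ for all $v$. From \eqref{eq:gram} and \eqref{eq:boolean} we get
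\begin{equation}\label{eq:D}
(DS)_{ij,k}=\tau_{ijk},\qquad T=DSD^T,\qquad D^TD=I+(\lambda^2-\lambda)S^{-1}.
\end{equation}
In particular, the columns of $D$ are orthogonal. Writing $\sigma_k=s_k+\lambda^2-\lambda$, we have
\begin{equation}\label{eq:marginal}
\sum_{i,j}\tau_{ijk}^2=s_k\sigma_k\qquad\text{and}\qquad \|T\|^2=\sum_k\sigma_k^2.
\end{equation}

Call an index $k$ \emph{high} if $s_k\geq\lambda^3$, and \emph{low} otherwise. Let $P$ be the projection onto the high coordinates. If $k$ is high then $\sigma_k\leq(1+1/\lambda)s_k$, so $\|DP\|_{\op}\leq\sqrt2$. The low indices are negligible, as
\begin{equation}\label{eq:low}
\sum_{k\text{ low}}\sigma_k^2\leq 2\lambda^3\sum_k s_k+2\lambda^4n=4\delta .
\end{equation}

\section{Separating the eigenvalue scales}\label{sec:scales}

In this section we show that $\tau$ is concentrated on triples of indices with nearly equal eigenvalues. Define
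$$t_{ab}=\frac{s_b-s_a}{s_a+s_b}\in(-1,1).$$

\begin{proposition}\label{prop:scales}
We have $\sum_{o,a,b}t_{ab}^2\,\tau_{oab}^2=O(\delta)$.
\end{proposition}

For a tensor $W$ of order three, let $\widetilde W$ be obtained by applying $D$ to the last index, so that $\widetilde W_{oacd}=\sum_bW_{oab}\tau_{bcd}/s_b$. By \eqref{eq:D}, we have $\widetilde\tau=T$ and
\begin{equation}\label{eq:tilde}
\langle\widetilde W,\widetilde{W'}\rangle=\sum_{o,a,b}W_{oab}W'_{oab}\,\frac{\sigma_b}{s_b}.
\end{equation}
We compare a lower and an upper bound for the symmetric bilinear form
$$F(W,W')=\sum_{o,a,c,d}\widetilde W_{oacd}\,\widetilde{W'}_{ocad}.$$
Note that $|F(W,W')|\leq\|\widetilde W\|\|\widetilde{W'}\|$. The lower bound is a version of the familiar fact that four exchangeable random variables have pairwise correlation at least $-1/3$.

\begin{lemma}\label{lem:lower}
Every tensor $W$ of order three satisfies
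$$\|W\|^2+3F(W,W)\geq-4\lambda^3\sum_{o,a,b}\frac{W_{oab}^2}{s_b}.$$
\end{lemma}

\begin{proof}
Write $W=\sum_vW_v\otimes x_v$, where the $W_v$ are $n\times n$ matrices, and let $w=\sum_v\|W_v\|^2$. By \eqref{eq:gram}, $w=\sum_{o,a,b}W_{oab}^2/s_b$. Since $\widetilde W=\sum_vW_v\otimes x_v\otimes x_v$, we have
$$\|W\|^2=\sum_{u,v}\langle W_u,W_v\rangle B_{uv}\qquad\text{and}\qquad F(W,W)=\sum_{u,v}\langle W_ux_v,W_vx_u\rangle B_{uv}.$$
For $p\in\{1,2,3,4\}$, define a tensor of order five by
$$\Psi_p(o,a_1,a_2,a_3,a_4)=\sum_vW_v(o,a_p)\prod_{q\neq p}x_v(a_q).$$
Using \eqref{eq:boolean} and $\|W_vx_v\|^2\leq\lambda\|W_v\|^2$, we find for $p\neq q$ that
\begin{align*}
\|\Psi_p\|^2&=\sum_{u,v}\langle W_u,W_v\rangle (B_{uv})^3\leq\|W\|^2+\lambda^3w,\\
\langle\Psi_p,\Psi_q\rangle&=\sum_{u,v}\langle W_ux_v,W_vx_u\rangle (B_{uv})^2\leq F(W,W)+\lambda^3w.
\end{align*}
The lemma follows by expanding $\|\Psi_1+\Psi_2+\Psi_3+\Psi_4\|^2\geq0$.
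\end{proof}

The upper bound concerns one particular reweighting of $\tau$. It was suggested by the operator form of weak monotonicity of quantum entropy \cite{LKH}, but we prove it directly.

\begin{lemma}\label{lem:upper}
The tensor $Y_{oab}=(1+t_{ab})^2\tau_{oab}$ satisfies $F(Y,Y)\leq\|T\|^2$.
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ be independent real random variables with density $2x/\sinh(\pi x)$. Their characteristic function is $y\mapsto\cosh^{-2}(y/2)$, so
$$\frac{(1+t_{ab})^2}{s_b}=\frac1{s_a}\cdot\frac{4s_as_b}{(s_a+s_b)^2}=\frac{1}{s_a}\cosh^{-2}\Big(\frac12\log\frac{s_a}{s_b}\Big)=\mathbb{E}\big[s_a^{\mathrm{i}\xi-1}s_b^{-\mathrm{i}\xi}\big].$$
Let $U^\xi=DS^{1+\mathrm{i}\xi}D^T$, that is, $U^\xi_{ob,db'}=\sum_a\tau_{oba}\,s_a^{\mathrm{i}\xi-1}\,\tau_{db'a}$. The columns of $D$ are orthogonal, so $\|U^\xi\|=\|T\|$ for every $\xi$. Now
\begin{align*}
F(Y,Y)&=\sum_{o,a,b,b',c,d}\frac{(1+t_{ab})^2}{s_b}\,\tau_{oab}\tau_{bcd}\cdot\frac{(1+t_{cb'})^2}{s_{b'}}\,\tau_{ocb'}\tau_{b'ad}\\
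&=\mathbb{E}\sum_{o,b,b',d}s_b^{-\mathrm{i}\xi}s_{b'}^{-\mathrm{i}\xi'}\,U^\xi_{ob,db'}\,U^{\xi'}_{bd,ob'}.
\end{align*}
By the Cauchy--Schwarz inequality, the last sum has modulus at most $\|T\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
Denote the sum by $\Theta$, and let $Z=Y-\tau$, so that $Z_{oab}=(2t_{ab}+t_{ab}^2)\tau_{oab}$. Since $\tau$ is symmetric and $t_{ab}=-t_{ba}$, we have $\sum t_{ab}^r\tau_{oab}^2=0$ for odd $r$. Therefore
$$\|Z\|^2=\sum_{o,a,b}(4t_{ab}^2+t_{ab}^4)\tau_{oab}^2\leq5\Theta.$$
As $\widetilde\tau=T$ is symmetric, $F(\tau,\tau)=\|T\|^2$. For the same reason, \eqref{eq:tilde} gives
$$F(\tau,Y)=\langle\widetilde\tau,\widetilde Y\rangle\geq\sum_{o,a,b}(1+t_{ab})^2\tau_{oab}^2=\|\tau\|^2+\Theta.$$
Hence, by Lemma \ref{lem:upper} and \eqref{eq:norms},
$$F(Z,Z)\leq2\|T\|^2-2\|\tau\|^2-2\Theta\leq2\delta-2\Theta.$$

Split $Z=W+W'$, where $W$ keeps the entries with $b$ high and $W'$ those with $b$ low. We have $\|W\|^2\leq 5\Theta$ and $\|\widetilde W\|^2\leq10\Theta$. Since $|Z_{oab}|\leq3|\tau_{oab}|$, it follows from \eqref{eq:marginal}, \eqref{eq:low} and \eqref{eq:tilde} that $\|\widetilde{W'}\|^2\leq36\delta$. Thus
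$$F(W,W)=F(Z,Z)-2F(W,W')-F(W',W')\leq-2\Theta+O\big(\delta+\sqrt{\delta\Theta}\big).$$
Moreover, $\sum W_{oab}^2/s_b\leq9\sum_{b\text{ high}}\sigma_b\leq18\lambda n$. So Lemma \ref{lem:lower} yields
$$-72\delta\leq\|W\|^2+3F(W,W)\leq5\Theta-6\Theta+O\big(\delta+\sqrt{\delta\Theta}\big),$$
which implies $\Theta=O(\delta)$.
\end{proof}

\section{An almost associative product}\label{sec:product}

The \emph{level} of an index $i$ is $\lfloor\log_2s_i\rfloor$. A triple of indices is \emph{balanced} if all three are high and their levels pairwise differ by at most one. Define a symmetric tensor $\nu$ by
$$\nu_{ijk}=\begin{cases}\tau_{ijk}/(s_is_js_k)^{1/3}&\text{if $(i,j,k)$ is balanced,}\\0&\text{otherwise.}\end{cases}$$
Let $M$ be the $n^2\times n$ matrix with $M_{ij,k}=\nu_{ijk}$. It gives a commutative product
$$x*y=M^T(x\otimes y)$$
on $\R^n$, whose values are supported on the high coordinates. The goal of this section is the following result.

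\begin{proposition}\label{prop:product}
For vertices $u,v$, let $p_{uv}=x_u*x_v$ and
$$\eps_{uv}=\big|\|p_{uv}\|^2-A_{uv}\big|+\|Mp_{uv}-p_{uv}\otimes p_{uv}\|+\|Dp_{uv}-p_{uv}\otimes p_{uv}\|.$$
Then $\sum_{u,v}\eps_{uv}^2=O(\delta)$.
\end{proposition}

We write $Z\approx Z'$ if $\|Z-Z'\|^2=O(\delta)$, and call a matrix \emph{bounded} if its operator norm is $O(1)$. The relation $\approx$ is preserved by permuting indices and by multiplying by bounded matrices. A matrix is \emph{banded} if the indices of each nonzero entry have levels within $O(1)$ of each other.

For an $n^2\times n^2$ matrix $Z$, let $Z^\sharp_{ab,cd}=Z_{ac,bd}$. Note that $T^\sharp=T$. Put
$$H=MM^T,\qquad K=H^\sharp,\qquad E=DP-M.$$
Thus $K_{ab,cd}=\sum_e\nu_{ace}\nu_{bde}$. Both $H$ and $K$ are symmetric and banded, and $E=EP$. The product is associative precisely when $H=K$.

\begin{lemma}\label{lem:calculus}
The matrices $M,H,K,E$ are bounded. Moreover,
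\begin{itemize}
\item[(a)] $DS\approx MS\approx(S\otimes I)M$ and $ES\approx0$;
\item[(b)] $M^TMS\approx (DP)^TDPS\approx S$;
\item[(c)] $T\approx MSM^T\approx(S\otimes I)H\approx(S\otimes I)K$;
\item[(d)] $KT\approx T\approx TK$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $M$ into blocks according to the levels of the three indices. A nonzero block whose columns have level $\ell$ arises from a submatrix of $DP$ by multiplying row $(i,j)$ by $(4^\ell/(s_is_j))^{1/3}$ and column $k$ by $(s_k/2^\ell)^{2/3}$. These factors are $O(1)$, so the block is bounded. Each row or column of blocks contains $O(1)$ nonzero blocks, so $M$ is bounded. Hence so are $H$, $E$ and $K=(I\otimes M^T)(M\otimes I)$.

(a) The first three matrices have entries $\tau_{ijk}$, $s_k\nu_{ijk}$ and $s_i\nu_{ijk}$. If $i,j,k$ are all high, then these numbers differ by
$$O\big((|t_{ij}|+|t_{jk}|+|t_{ik}|)\,|\tau_{ijk}|\big).$$
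For a balanced triple this follows from the definition of $\nu$, and for an unbalanced one it holds because one of the three terms in the bracket is at least $1/3$. By Proposition \ref{prop:scales}, the squares of these differences sum to $O(\delta)$. The triples with a low index contribute at most $12\delta$, by \eqref{eq:marginal} and \eqref{eq:low}. Finally, $ES=(DS-MS)P$.

(b) By \eqref{eq:D} and \eqref{eq:low}, we have $(DP)^TDPS=P(S+(\lambda^2-\lambda)I)\approx S$. The matrix $(DP)^TDP-M^TM$ is banded and equals $Z_1+Z_2$, where $Z_1=(DP)^TE$ and $Z_2=E^TM$. Considering only the entries on which $Z_1+Z_2$ is nonzero, we get
$$\|(Z_1+Z_2)S\|\leq\|Z_1S\|+O(\|SZ_2\|)=O(\|ES\|)=O(\sqrt\delta).$$

(c) We have $\|D(I-P)SD^T\|^2=\sum_{k\text{ low}}\sigma_k^2\leq4\delta$. Together with (a), this gives
$$T\approx(DP)S(DP)^T\approx MSM^T\approx(S\otimes I)H.$$
The operation $\sharp$ does not move the first index, so applying it shows that $T\approx(S\otimes I)K$ as well.

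(d) Transposing (c) gives $K(S\otimes I)\approx H(S\otimes I)$. So, by (a) and (b),
$$KMS\approx K(S\otimes I)M\approx H(S\otimes I)M\approx HMS=M(M^TMS)\approx MS.$$
Multiplying by $M^T$ on the right yields $KT\approx T$, and $TK\approx T$ is its transpose.
\end{proof}

Proposition \ref{prop:product} follows from the next three claims. We will use that, by \eqref{eq:gram}, every linear map $Z$ defined on $\R^n\otimes\R^n$ satisfies
\begin{equation}\label{eq:pairs}
\sum_{u,v}\|Z(x_u\otimes x_v)\|^2=\|Z(S\otimes S)^{1/2}\|^2.
\end{equation}

\begin{claim}
$\sum_{u,v}(\|p_{uv}\|^2-A_{uv})^2=O(\delta)$.
\end{claim}

\begin{proof}
By the definition of $K$,
\begin{equation}\label{eq:pnorm}
\|p_{uv}\|^2=\langle x_u\otimes x_v,H(x_u\otimes x_v)\rangle=\langle x_u\otimes x_u,K(x_v\otimes x_v)\rangle.
\end{equation}
Since $(B_{uv})^2=\langle x_u\otimes x_u,x_v\otimes x_v\rangle$, it follows that
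$$\sum_{u,v}\big(\|p_{uv}\|^2-(B_{uv})^2\big)^2=\trace\big((K-I)T(K-I)T\big)\leq\|(K-I)T\|^2=O(\delta).$$
It remains to note that $\sum_{u,v}((B_{uv})^2-A_{uv})^2=\delta$.
\end{proof}

\begin{claim}
$\sum_{u,v}\|(D-M)p_{uv}\|^2=O(\delta)$.
\end{claim}

\begin{proof}
By \eqref{eq:pairs}, the sum equals $\|EM^T(S\otimes S)^{1/2}\|^2$. Each nonzero column $(i,j)$ of $M^T$ has $s_j\leq4s_i$, so this is at most $4\|EM^T(S\otimes I)\|^2$. By Lemma \ref{lem:calculus}(a), $EM^T(S\otimes I)\approx ESM^T\approx0$.
\end{proof}

\begin{claim}
$\sum_{u,v}\|Mp_{uv}-p_{uv}\otimes p_{uv}\|^2=O(\delta)$.
\end{claim}

\begin{proof}
Define a commutative bilinear product on $\R^n\otimes\R^n$ by $(x\otimes x')*(y\otimes y')=(x*y)\otimes(x'*y')$. Let $y_u=Mx_u$ and $r_u=(D-M)x_u$. Then $x_u\otimes x_u=y_u+r_u$, and so
\begin{equation}\label{eq:four}
p_{uv}\otimes p_{uv}=y_u*y_v+r_u*r_v+r_u*y_v+r_v*y_u.
\end{equation}

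We begin with the first term. Writing it in coordinates gives $y_u*y_v=L(x_u\otimes x_v)$, where
$$L_{ab,cd}=\sum_{i,j,k,l}\nu_{ijc}\nu_{kld}\nu_{ika}\nu_{jlb}=(K^2)_{ac,db}.$$
By Lemma \ref{lem:calculus}, $(S\otimes I)K^2\approx TK\approx T$. As $T$ is a symmetric tensor, we deduce that $(S\otimes I)L\approx T\approx(S\otimes I)H$. Now $Mp_{uv}=H(x_u\otimes x_v)$, and $L-H$ is banded. Hence, by \eqref{eq:pairs},
$$\sum_{u,v}\|y_u*y_v-Mp_{uv}\|^2=\|(L-H)(S\otimes S)^{1/2}\|^2=O\big(\|(S\otimes I)(L-H)\|^2\big)=O(\delta).$$

We next show that the other terms of \eqref{eq:four} are small. Let $(a_u)$ and $(b_v)$ be families in $\R^n\otimes\R^n$, and put $\Gamma=\sum_ua_ua_u^T$ and $\Lambda=\sum_vb_vb_v^T$. Then
\begin{equation}\label{eq:families}
\sum_{u,v}\|a_u*b_v\|^2=\sum\Gamma_{ij,i'j'}\,\Lambda_{kl,k'l'}\,H_{ik,i'k'}\,H_{jl,j'l'}=\langle\Gamma^\sharp,K\Lambda^\sharp K\rangle,
\end{equation}
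where the middle sum is over all eight indices. For our two families, the relevant matrices are
$$R=\sum_ur_ur_u^T=ESE^T+D(I-P)SD^T\approx0\qquad\text{and}\qquad T_0=\sum_vy_vy_v^T=MSM^T\approx T.$$
So \eqref{eq:families} gives $\sum_{u,v}\|r_u*r_v\|^2=O(\|R\|^2)=O(\delta)$. Also, $KT_0^\sharp K\approx KTK\approx T\approx T_0^\sharp$, and therefore
$$\sum_{u,v}\|r_u*y_v\|^2=\langle R,T_0\rangle+O(\delta).$$
It remains to bound
\begin{equation}\label{eq:last}
\langle R,T_0\rangle=\|S^{1/2}M^TES^{1/2}\|^2+\|S^{1/2}M^TD(I-P)S^{1/2}\|^2.
\end{equation}
By the Cauchy--Schwarz inequality, the first term is at most $\|SM^TE\|\|M^TES\|$. This is $O(\delta)$, because $M^TES\approx0$ and, by Lemma \ref{lem:calculus}(a) and (b),
$$SM^TE=SM^TDP-SM^TM\approx S(DP)^TDP-S\approx0.$$
For the second term, the orthogonality of the columns of $D$ gives $M^TD(I-P)=-E^TD(I-P)$. So this term is at most
$$\|ES^{1/2}\|^2\,\|D(I-P)S^{1/2}\|_{\op}^2\leq\lambda^{-3}\|ES\|^2\cdot2\lambda^3=O(\delta).$$
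Here we used that $E=EP$, and that $\sigma_k\leq 2\lambda^3$ for low $k$. Thus \eqref{eq:last} is $O(\delta)$, as needed.
\end{proof}

\section{From products to cliques}\label{sec:rounding}

In this section we deduce Theorem \ref{thm:main} from Proposition \ref{prop:product}. Fix an absolute constant $\kappa\geq\max(1,10\|K\|_{\op})$, and then a sufficiently small absolute constant $\eta>0$. We assume that $\lambda$ is large in terms of $\eta$. Until the final step, implied constants do not depend on $\eta$. All pairs of vertices are ordered, and the two vertices may coincide.

Call a pair $(u,v)$ \emph{good} if $A_{uv}=1$ and $\eps_{uv}\leq\eta$. Let $p,p'$ be the products of two good pairs. They are supported on the high coordinates, so \eqref{eq:D} gives
$$\langle p,p'\rangle=\langle Dp,Dp'\rangle+O(1/\lambda)=\langle p,p'\rangle^2+O(\eta).$$
Thus $\langle p,p'\rangle$ is either $O(\eta)$ or $1+O(\eta)$. In the second case $\|p-p'\|=O(\sqrt\eta)$, so this case defines an equivalence relation on the good pairs. Let $\mathcal E_1,\dots,\mathcal E_N$ be its classes, and let $\eps_\alpha$ be the minimum of $\eps_{uv}$ over $\mathcal E_\alpha$.

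\begin{claim}\label{cl:z}
For each $\alpha$ there is a unit vector $z_\alpha$, supported on high coordinates from three consecutive levels, such that
$$\|Mz_\alpha-z_\alpha\otimes z_\alpha\|+\|Dz_\alpha-z_\alpha\otimes z_\alpha\|=O(\eps_\alpha).$$
For a good pair $(u,v)$, the inner product $\langle p_{uv},z_\alpha\rangle$ is $1+O(\eta)$ if $(u,v)\in\mathcal E_\alpha$, and $O(\eta)$ otherwise. Also, $\langle z_\alpha,z_\beta\rangle=O(\eta)$ for $\alpha\neq\beta$.
\end{claim}

\begin{proof}
Let $p$ be the product of a pair in $\mathcal E_\alpha$ attaining $\eps_\alpha$, and let $w_\ell$ be the squared norm of its restriction to level $\ell$. The entries of $Mp$ vanish when the two levels differ by at least two. Hence $\sum_{|\ell-\ell'|\geq2}w_\ell w_{\ell'}\leq\eps_\alpha^2$. As $\sum_\ell w_\ell\geq1/2$, some $\ell$ satisfies $\sum_{\ell':|\ell-\ell'|\geq2}w_{\ell'}\leq2\eps_\alpha^2$. Restrict $p$ to the levels $\ell-1,\ell,\ell+1$ and normalise to obtain $z_\alpha$. Then $\|z_\alpha-p\|=O(\eps_\alpha)$. All assertions follow, since $M$ and $DP$ are bounded.
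\end{proof}

Define
$$f_\alpha(v)=\langle x_v,z_\alpha\rangle,\qquad \rho_\alpha=\sum_vf_\alpha(v)^2=z_\alpha^TSz_\alpha,\qquad U_\alpha=\{v:f_\alpha(v)\geq0.8\}.$$
Note that $|f_\alpha(v)|\leq\sqrt\lambda$ and $\rho_\alpha\geq\lambda^3$. Every index $i$ occurring in the support of $Mz_\alpha-z_\alpha\otimes z_\alpha$ has $s_i=O(\rho_\alpha)$. So \eqref{eq:pairs} gives
$$\sum_{u,v}\big(\langle p_{uv},z_\alpha\rangle-f_\alpha(u)f_\alpha(v)\big)^2=\sum_{u,v}\langle x_u\otimes x_v,Mz_\alpha-z_\alpha\otimes z_\alpha\rangle^2=O(\rho_\alpha^2\eps_\alpha^2).$$
Call $(u,v)$ \emph{$\alpha$-faulty} if $|\langle p_{uv},z_\alpha\rangle-f_\alpha(u)f_\alpha(v)|>0.01$. There are $O(\rho_\alpha^2\eps_\alpha^2)$ such pairs.

\begin{claim}\label{cl:U}
We have $\rho_\alpha/2\leq|U_\alpha|\leq2\rho_\alpha$, and $|U_\alpha\cap U_\beta|\leq5\lambda$ for $\alpha\neq\beta$. Moreover, there is a set $X_\alpha$ of at most $6\lambda^2$ vertices such that every $u\notin X_\alpha$ satisfies
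$$-0.8<f_\alpha(u)\leq1.1\qquad\text{and}\qquad|\{v\in U_\alpha:\|p_{uv}\|^2>\kappa\}|\leq|U_\alpha|/4.$$
\end{claim}

\begin{proof}
If $v\in U_\alpha\cap U_\beta$, then $\langle x_v,z_\alpha+z_\beta\rangle\geq1.6>1.1\|z_\alpha+z_\beta\|$. So the bound on the intersection follows from Lemma \ref{lem:few}. From now on we drop the subscript $\alpha$.

Clearly $|U|\leq\rho/0.64\leq 2\rho$. Since $\|DSz\|=O(\rho)$, Claim \ref{cl:z} and \eqref{eq:D} give
$$\sum_vf(v)^3=\langle DSz,z\otimes z\rangle\geq\langle DSz,Dz\rangle-O(\eta\rho)\geq\rho-O(\eta\rho).$$
By Lemma \ref{lem:few}, at most $5\lambda$ vertices have $f(v)>1.1$, and they contribute at most $5\lambda^{5/2}\leq\eta\rho$ to this sum. Let $w$ be the sum of $f(v)^2$ over the vertices with $0.8\leq f(v)\leq1.1$. Then $\sum_vf(v)^3\leq0.8\rho+0.3w+\eta\rho$. It follows that $w\geq(2/3-O(\eta))\rho$, and $|U|\geq w/1.21\geq\rho/2$.

Let $U'=\{v:f(v)\leq-0.8\}$, and suppose that it is nonempty. Let $\bar x$ and $\bar x'$ be the averages of $x_v$ over $U$ and $U'$. As $\langle\bar x,\bar x'\rangle\geq0$, we have
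$$1.6^2\leq\langle\bar x-\bar x',z\rangle^2\leq\|\bar x\|^2+\|\bar x'\|^2\leq2+\frac\lambda{|U|}+\frac\lambda{|U'|}.$$
Hence $|U'|\leq2\lambda$.

Finally, let $y=K\sum_{v\in U}x_v\otimes x_v$. Then $\|y\|\leq\|K\|_{\op}(|U|^2+\lambda^2|U|)^{1/2}\leq\kappa|U|/5$. By \eqref{eq:pnorm},
$$\sum_{v\in U}\|p_{uv}\|^2=\langle x_u\otimes x_u,y\rangle.$$
Lemma \ref{lem:few}, applied to the vectors $x_u\otimes x_u$, shows that this is at most $\kappa|U|/4$ for all but $5\lambda^2$ vertices $u$. Altogether we exclude at most $5\lambda+2\lambda+5\lambda^2\leq6\lambda^2$ vertices.
\end{proof}

Let $X'_\alpha$ be the set of vertices $u$ for which more than $|U_\alpha|/4$ pairs $(u,v)$ are $\alpha$-faulty. Then $|X'_\alpha|=O(\rho_\alpha\eps_\alpha^2)$. We set
$$Q_\alpha=U_\alpha\setminus(X_\alpha\cup X'_\alpha),$$
so that $|Q_\alpha|\geq\rho_\alpha/4$.

\begin{claim}\label{cl:cover}
Every vertex lies in $O(\lambda)$ of the sets $Q_\alpha$. Moreover, $\sum_\alpha\rho_\alpha=O(\lambda n)$ and $\sum_\alpha\rho_\alpha^2\eps_\alpha^2=O(\delta)$.
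\end{claim}

\begin{proof}
Say that $(u,v)$ is \emph{attached} to $\alpha$ if $\|p_{uv}\|^2\leq\kappa$ and $\langle p_{uv},z_\alpha\rangle\geq1/2$. By the definition of $Q_\alpha$, for each $u\in Q_\alpha$ at least $|U_\alpha|/2\geq\rho_\alpha/4$ pairs $(u,v)$ are attached to $\alpha$.

On the other hand, a pair is attached to at most $8\kappa$ indices. Suppose that it is attached to $k=\lfloor8\kappa\rfloor+1$ of them, and let $z$ be the sum of the corresponding vectors $z_\alpha$. Then
$$k^2/4\leq\kappa\|z\|^2\leq\kappa\big(k+O(\eta k^2)\big)\leq2\kappa k,$$
a contradiction.

If $(u,v)$ is attached to $\alpha$, then $\langle p_{uv},S^{-1}p_{uv}\rangle\geq1/(4\rho_\alpha)$ by the Cauchy--Schwarz inequality. Thus the number of sets $Q_\alpha$ containing $u$ is at most
$$128\kappa\sum_v\langle p_{uv},S^{-1}p_{uv}\rangle=128\kappa\sum_{j,k}\frac{s_j}{s_k}(Mx_u)_{jk}^2=O(\|Mx_u\|^2)=O(\lambda).$$
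Here we used \eqref{eq:gram} and the identity $p_{uv}(k)=\sum_j(Mx_u)_{jk}x_v(j)$. It follows that $\sum_\alpha\rho_\alpha\leq4\sum_\alpha|Q_\alpha|=O(\lambda n)$.

Every pair $(u,v)$ attached to $\alpha$ has $\eps_{uv}\geq\eps_\alpha$. Indeed, if it is good, then it lies in $\mathcal E_\alpha$. If it is an edge but not good, then $\eps_{uv}>\eta$. If $A_{uv}=0$, then $\eps_{uv}\geq\|p_{uv}\|^2\geq1/4$. Since at least $\rho_\alpha^2/16$ pairs are attached to $\alpha$, we conclude that
$$\sum_\alpha\rho_\alpha^2\eps_\alpha^2\leq128\kappa\sum_{u,v}\eps_{uv}^2=O(\delta),$$
as claimed.
\end{proof}

We can now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sets $Q_\alpha$ satisfy (i) by Claims \ref{cl:U} and \ref{cl:cover}. From here on, implied constants may depend on the absolute constant $\eta$. Let $k_{uv}$ be the number of sets containing both $u$ and $v$.

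We first count the pairs with $A_{uv}=1$ and $k_{uv}=0$. By Proposition \ref{prop:product}, only $O(\delta)$ edges are not good. If $(u,v)\in\mathcal E_\alpha$ is not $\alpha$-faulty, then $f_\alpha(u)f_\alpha(v)\geq0.98$. The number of pairs that satisfy this inequality and have a vertex in $X_\alpha\cup X'_\alpha$ is at most
$$4\rho_\alpha\sum_{u\in X_\alpha\cup X'_\alpha}f_\alpha(u)^2\leq4\rho_\alpha\big(\lambda|X_\alpha|+1.21|X'_\alpha|\big)=O(\lambda^3\rho_\alpha+\rho_\alpha^2\eps_\alpha^2).$$
For any other such pair, both values of $f_\alpha$ lie in $(-0.8,1.1]$. Both are then at least $0.98/1.1>0.8$, so $u,v\in Q_\alpha$. Adding the faulty pairs and summing over $\alpha$ with Claim \ref{cl:cover}, we find that $O(\delta)$ pairs have $A_{uv}=1$ and $k_{uv}=0$.

Next, if $A_{uv}=0$ and $u,v\in Q_\alpha$, then either $(u,v)$ is $\alpha$-faulty or $\eps_{uv}\geq\|p_{uv}\|^2\geq1/4$. So there are $O(\delta)$ pairs with $A_{uv}=0$ and $k_{uv}\geq1$.

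If $k_{uv}\geq2$, then $(A_{uv}-k_{uv})^2\leq2k_{uv}(k_{uv}-1)$. We also have
$$\sum_{u,v}k_{uv}(k_{uv}-1)=\sum_{\alpha\neq\beta}|Q_\alpha\cap Q_\beta|^2\leq5\lambda\sum_vk_{vv}^2=O(\lambda^3n).$$
Together, these estimates give $\sum_{u,v}(A_{uv}-k_{uv})^2=O(\delta)$, which is (iii).

To obtain (ii), repeatedly delete from a set $Q_\alpha$ any vertex with fewer than $0.9|Q_\alpha|$ neighbours in the current set. Each step removes at most $2|Q_\alpha|$ pairs from $Q_\alpha\times Q_\alpha$, and at least $0.1|Q_\alpha|$ of them have $A_{uv}=0$. So the number of pairs removed, counted with multiplicity, is at most $20\sum_{A_{uv}=0}k_{uv}=O(\delta)$. Then discard the sets of size less than $\lambda^3$, which removes at most $\lambda^3\sum_\alpha|Q_\alpha|=O(\delta)$ further pairs. Each removal of a pair increases the left-hand side of (iii) by at most one, and (i) is preserved.
\end{proof}

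\begin{proof}[Proof of Corollary \ref{cor:clique}]
Apply Theorem \ref{thm:main} with $\lambda=|\lambda_n|\geq1$. By Tur\'an's theorem, at least $|Q_\alpha|^2/\omega$ pairs in $Q_\alpha\times Q_\alpha$ have $A_{uv}=0$. So (iii) gives $\sum_\alpha|Q_\alpha|^2\leq C\omega\lambda^4n$. It also gives $dn\leq\sum_\alpha|Q_\alpha|^2+C\lambda^4n$, and the result follows.
\end{proof}

We end the section by looking at dense graphs.

\begin{lemma}\label{lem:disjoint}
Let $\lambda=O(n^{1/4})$, and let $Q_1,\dots,Q_N$ satisfy (i). Then the union of the cliques on these sets is within $O(n^{23/12})$ edits of a disjoint union of cliques.
\end{lemma}

\begin{proof}
The sets of size less than $n^{2/3}$ cover at most $n^{2/3}\cdot C\lambda n=O(n^{23/12})$ pairs, and we discard them. Suppose that $k$ sets remain, of total size $h\geq kn^{2/3}$. By the Cauchy--Schwarz inequality,
$$h^2/n\leq\sum_{\alpha,\beta}|Q_\alpha\cap Q_\beta|\leq h+C\lambda k^2=h+o(h^2/n).$$
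Hence $h=O(n)$ and $k=O(n^{1/3})$. At most $C\lambda k^2=O(n^{11/12})$ vertices lie in two of the remaining sets, and we isolate these vertices.
\end{proof}

Theorem \ref{thm:dense} is immediate from Theorem \ref{thm:main} and Lemma \ref{lem:disjoint}. The lemma also shows that (iii) is tight. For infinitely many $n_0$, de Caen's construction \cite{deCaen} gives an $n_0$-vertex graph with least eigenvalue $-\lambda$, where $\lambda=\Theta(n_0^{1/4})$, at edit distance $\Omega(n_0^2)$ from every disjoint union of cliques (see \cite{JMTZ,RST}). For this graph, every family satisfying (i) has $\|A-\sum_\alpha J_{Q_\alpha}\|^2=\Omega(\lambda^4n_0)$. Disjoint copies give the lower bound $\Omega(\lambda^4n)$ for every multiple $n$ of $n_0$.

\section{MaxCut of graphs without large cliques}\label{sec:maxcut}

In this section we prove Theorems \ref{thm:Kt} and \ref{thm:degenerate}. Recall that
\begin{equation}\label{eq:surplus}
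4\surp(G)=\max_{y\in[-1,1]^n}(-y^TAy).
\end{equation}
In particular, the surplus does not increase on passing to an induced subgraph. We need two known results.

\begin{theorem}[Janzer--Tomon--Yip {\cite[Theorem 1.9]{JTY}}]\label{thm:bridge}
Let $Z$ be a real symmetric $n\times n$ matrix, and let $1\leq n'\leq n$. If all $n'\times n'$ principal submatrices of $Z$ have an eigenvalue at least $\lambda$, then some $y\in[-1,1]^n$ satisfies $y^TZy\geq\lambda(n-n'+1)$.
\end{theorem}

\begin{theorem}[Nikiforov \cite{Nikiforov}]\label{thm:nik}
For $t\geq3$, every $K_t$-free graph with $n$ vertices and $m$ edges satisfies $|\lambda_n|=\Omega_t(m^{t-1}/n^{2t-3})$.
\end{theorem}

Fix a graph $G$ with $m\geq 1$ edges, and write $s=\surp(G)\geq1/2$.

\begin{lemma}\label{lem:layers}
There is a partition $V(G)=V_0\cup V_1\cup\cdots$ such that, for all $j\geq0$, every eigenvalue of $G[V_j]$ is greater than $-2^j$, and $W_j=\bigcup_{i>j}V_i$ has at most $4s/2^j$ vertices.
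\end{lemma}

\begin{proof}
From any induced subgraph of $G$ one can delete at most $w=\lfloor4s/\lambda\rfloor$ vertices so that all remaining eigenvalues are greater than $-\lambda$. This is trivial if the subgraph has at most $w$ vertices. Otherwise, if it failed, then Theorem \ref{thm:bridge} for the negated adjacency matrix and \eqref{eq:surplus} would give $4s\geq\lambda(w+1)$, which is false. Starting with $W_{-1}=V(G)$, apply this to $G[W_{j-1}]$ with $\lambda=2^j$, and let $W_j$ be the deleted set.
\end{proof}

\begin{lemma}\label{lem:subadd}
The function $h(X)=\sqrt{e(G[X])+2s}$ satisfies $h(X\cup Y)\leq h(X)+h(Y)$ for disjoint $X,Y\subseteq V(G)$.
\end{lemma}

\begin{proof}
We may assume that $b=h(X)/h(Y)\leq1$. Using $y=\one_X-b\one_Y$ in \eqref{eq:surplus}, we get
$$e(X,Y)\leq\frac{e(G[X])+2s}{b}+b\,e(G[Y])\leq2h(X)h(Y).$$
Hence $h(X\cup Y)^2\leq(h(X)+h(Y))^2$.
\end{proof}

In the partition of Lemma \ref{lem:layers}, the set $V_0$ is independent, and $|V_j|\leq8s/2^j$ for $j\geq1$. If $G$ has clique number $\omega$, then Corollary \ref{cor:clique} gives
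\begin{equation}\label{eq:layer}
e(G[V_j])=O(\omega8^js)\qquad\text{for all }j\geq0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:degenerate}]
By degeneracy, $e(G[W_J])\leq4ds/2^J$ for all $J\geq0$. So Lemma \ref{lem:subadd} and \eqref{eq:layer} give
$$m\leq\Big(h(W_J)+\sum_{j=0}^Jh(V_j)\Big)^2=O\big(s(\omega8^J+d/2^J)\big).$$
As $\omega\leq2d$, we can choose $J\geq0$ with $2^J=\Theta((d/\omega)^{1/4})$. Then $m=O(s\omega^{1/4}d^{3/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kt}]
By Theorem \ref{thm:nik}, for $j\geq1$ we have
$$e(G[V_j])=O_t\Big(\big(2^j|V_j|^{2t-3}\big)^{\frac1{t-1}}\Big)=O_t\Big(s\,(s/4^j)^{\frac{t-2}{t-1}}\Big).$$
This bound decreases geometrically in $j$, while the bound in \eqref{eq:layer} increases geometrically. They have the same order when $2^j=s^{(t-2)/(5t-7)}$, and their common value is then $s^{(8t-13)/(5t-7)}$. Only $O(\log(2+s))$ of the sets $V_j$ are nonempty. So by Lemma \ref{lem:subadd},
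$$m=O_t\Big(s^{\frac{8t-13}{5t-7}}+s\log^2(2+s)\Big)=O_t\Big(s^{\frac{8t-13}{5t-7}}\Big),$$
which is the required bound.
\end{proof}

\section{Strongly regular graphs}\label{sec:srg}

In this section we prove Theorem \ref{thm:srg}. Let $G$ be a primitive strongly regular graph of degree $k$ on $n$ vertices, in which adjacent vertices have $a$ common neighbours and non-adjacent vertices have $c$. Its eigenvalues $k>r>-\lambda$ satisfy $r>0$ and
\begin{equation}\label{eq:srg}
k=c+r\lambda,\qquad a=c+r-\lambda,\qquad k(k-a-1)=(n-k-1)c.
\end{equation}
If $G$ is a conference graph, then $n\leq4\lambda^2$ and there is nothing to prove. Otherwise $\lambda$ is an integer. These facts can be found in \cite{BVM}. We use the following two bounds.

\begin{theorem}[Neumaier {\cite[Theorem 3.1]{Neumaier}}; Koolen--Lv--Markowsky--Park {\cite[Theorem 1.3]{KLMP}}]\label{thm:known}
Suppose that $G$ is not a conference graph. Then $c\leq\lambda^3(2\lambda-3)$. If, in addition, $G$ is neither a Latin square graph nor a Steiner graph, then $a\leq\frac83\lambda(c-1)-\frac23c+3\lambda-\frac{10}3$.
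\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:srg}]
Theorem \ref{thm:known} gives $c\leq2\lambda^4$ and $a\leq3\lambda c$. By \eqref{eq:srg}, it follows that
\begin{equation}\label{eq:kc}
k\leq5\lambda^2c\qquad\text{and}\qquad n\leq1+k+k^2/c=O(\lambda^2k).
\end{equation}
So it is enough to bound $k$. Suppose that $k\geq C'\lambda^4$, where $C'$ is a large constant. No implied constant below depends on $C'$. We will show that $c=O(\lambda^2)$, which contradicts \eqref{eq:kc}.

Since $k\leq10\lambda^6$, the number $\lambda$ is large. Also $c\leq k/10$, so $n\geq2k-c\geq1.9k$, and \eqref{eq:srg} gives $c\leq3k^2/n$. If $G[Q]$ has minimum degree at least $0.9|Q|$, then
$$0.9|Q|^2\leq\one_Q^TA\one_Q\leq\frac kn|Q|^2+r|Q|,$$
and so $|Q|\leq3r\leq3k/\lambda$. Let $C$ be the constant of Theorem \ref{thm:main}, and put $q_0=k/(4C\lambda)\geq C'\lambda^3/(4C)$.

\begin{claim}\label{cl:count}
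Suppose that a family of vertex sets with sizes in $[q_0,3k/\lambda]$ covers at least $nk/4$ ordered pairs, and that any two of the sets share at most $b$ vertices. Then $c=O(b\lambda^2)$.
\end{claim}

\begin{proof}
The total size $h$ of the sets is at least $n\lambda/12\geq2n$, and there are at most $h/q_0$ sets. Summing the sizes of all pairwise intersections, we get
$$\frac{h^2}{2n}\leq\frac{h^2}n-h\leq b\,\frac{h^2}{q_0^2}.$$
Hence $c\leq3k^2/n\leq6bk^2/q_0^2=O(b\lambda^2)$.
\end{proof}

The sets given by Theorem \ref{thm:main} cover at least $nk/2$ ordered pairs. Those of size less than $q_0$ cover at most $q_0\cdot C\lambda n=nk/4$, and we discard them. Claim \ref{cl:count} with $b=C\lambda$ shows that $c=O(\lambda^3)$, so $c\leq q_0/2$. Any two vertices of a remaining set have at least $0.8q_0>c$ common neighbours. Thus all remaining sets are cliques. Extend each of them to a maximal clique, and remove repetitions.

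Let $Q$ be one of these maximal cliques, and let $w\notin Q$ have $g$ neighbours in $Q$. Since $w$ has a non-neighbour in $Q$, we have $g\leq c\leq|Q|/2$. Let $X$ be the set of its neighbours in $Q$, and let $Y$ be a set of $g$ other vertices of $Q$. The vector $y=\one_Y-\one_X+(g/\lambda)\one_{\{w\}}$ satisfies
$$0\leq y^T(A+\lambda I)y=2g(\lambda-1)-g^2/\lambda,$$
so $g\leq2\lambda^2$. This is the standard clique estimate going back to \cite{Hoffman}. Now count the paths of length two from a fixed vertex of $Q$ to another vertex of $Q$ whose middle vertex is outside $Q$. We get
$$(|Q|-1)(a+2-|Q|)\leq2\lambda^2k,$$
and hence $a+2-|Q|=O(\lambda^3)$.

Suppose that another clique $Q'$ of the family shares two vertices with $Q$. A vertex of $Q'\setminus Q$ is adjacent to all of $Q\cap Q'$, so $|Q\cap Q'|\leq2\lambda^2$. Then
$$a+2\geq|Q\cup Q'|\geq|Q|+q_0-2\lambda^2.$$
This forces $q_0=O(\lambda^3)$, which is impossible for large $C'$. So Claim \ref{cl:count} applies with $b=1$, and gives $c=O(\lambda^2)$.
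\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:main} also describes sparse graphs of small surplus. Let $G$ have maximum degree $\Delta$, and let $\lambda\geq1$. Deleting at most $4\surp(G)/\lambda$ vertices as in Lemma \ref{lem:layers}, we find sets satisfying (i) and (ii) with
$$\Big\|A-\sum_\alpha J_{Q_\alpha}\Big\|^2=O\Big(\lambda^4n+\frac{\Delta\surp(G)}{\lambda}\Big).$$
So, as $d\to\infty$, a $d$-regular graph with surplus $o(nd^{1/4})$ is within $o(nd)$ edits of a union of cliques covering each vertex $o(d^{1/4})$ times. This extends the stability theorem for the surplus in \cite{JTY} to all densities.

We have not determined the least possible surplus of $K_t$-free graphs, and we do not claim that the exponent in Theorem \ref{thm:Kt} is optimal. The graphs that make Theorem \ref{thm:main} tight contain cliques of unbounded size, so they do not rule out an improvement. It would also be interesting to know whether Theorem \ref{thm:main} remains true, with the same error term, when each vertex is allowed to lie in only $\lceil\lambda\rceil$ sets.

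\begin{thebibliography}{99}

\bibitem{Alon} N. Alon. Bipartite subgraphs. \emph{Combinatorica}, 16:301--311, 1996.

\bibitem{ABKS} N. Alon, B. Bollob\'as, M. Krivelevich and B. Sudakov. Maximum cuts and judicious partitions in graphs without short cycles. \emph{J. Combin. Theory Ser. B}, 88:329--346, 2003.

\bibitem{BDHR} A. Boralevi, J. Draisma, E. Horobe\c{t} and E. Robeva. Orthogonal and unitary tensor decomposition from an algebraic perspective. \emph{Israel J. Math.}, 222:223--260, 2017.

\bibitem{BVM} A. E. Brouwer and H. Van Maldeghem. \emph{Strongly Regular Graphs}. Cambridge University Press, 2022.

\bibitem{deCaen} D. de Caen. Large equiangular sets of lines in Euclidean space. \emph{Electron. J. Combin.}, 7:R55, 2000.

\bibitem{CGS} P. J. Cameron, J.-M. Goethals and J. J. Seidel. The Krein condition, spherical designs, Norton algebras and permutation groups. \emph{Indag. Math.}, 40:196--206, 1978.

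\bibitem{CGSS} P. J. Cameron, J.-M. Goethals, J. J. Seidel and E. E. Shult. Line graphs, root systems, and elliptic geometry. \emph{J. Algebra}, 43:305--327, 1976.

\bibitem{Edwards} C. S. Edwards. Some extremal properties of bipartite subgraphs. \emph{Canad. J. Math.}, 25:475--485, 1973.

\bibitem{GJS} S. Glock, O. Janzer and B. Sudakov. New results for MaxCut in $H$-free graphs. \emph{J. London Math. Soc.}, 108:441--481, 2023.

\bibitem{Hoffman} A. J. Hoffman. On spectrally bounded graphs. In \emph{A Survey of Combinatorial Theory}, pages 277--283. North-Holland, 1973.

\bibitem{JTY} O. Janzer, I. Tomon and F. Yip. Tight bounds for positive discrepancy via eigenvalues. arXiv:2609.37961, 2026.

\bibitem{JMTZ} Z. Jin, A. Milojevi\'c, I. Tomon and S. Zhang. From small eigenvalues to large cuts, and Chowla's cosine problem. arXiv:2509.03490, 2025.

\bibitem{KKY} H. K. Kim, J. H. Koolen and J. Y. Yang. A structure theory for graphs with fixed smallest eigenvalue. \emph{Linear Algebra Appl.}, 504:1--13, 2016.

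\bibitem{KLMP} J. H. Koolen, C. Lv, G. Markowsky and J. Park. An improved bound for strongly regular graphs with smallest eigenvalue $-m$. arXiv:2506.04964, 2025.

\bibitem{LKH} T.-C. Lin, I. H. Kim and M.-H. Hsieh. A new operator extension of strong subadditivity of quantum entropy. \emph{Lett. Math. Phys.}, 113, 2023.

\bibitem{Neumaier} A. Neumaier. Strongly regular graphs with smallest eigenvalue $-m$. \emph{Arch. Math.}, 33:392--400, 1979.

\bibitem{Nikiforov} V. Nikiforov. The smallest eigenvalue of $K_r$-free graphs. \emph{Discrete Math.}, 306:612--616, 2006.

\bibitem{RST} E. R\"aty, B. Sudakov and I. Tomon. Positive discrepancy, MaxCut, and eigenvalues of graphs. arXiv:2311.02070.

\bibitem{Shankar} A. Shankar. A quarter-power bound for Chowla's cosine problem. arXiv:2611.11144, 2026.

\bibitem{XZ} L. Xu and B. Zhou. Positive discrepancy of graphs far from Tur\'an graphs. arXiv:2610.02681, 2026.

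\bibitem{Yip} F. Yip. Lower bounds for the magnitude of the minimum eigenvalue of graphs with applications to MaxCut and Chowla's cosine problem. arXiv:2610.01657, 2026.

\end{thebibliography}

\end{document}
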